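# Exact edge asymptotics for the density of states of the H^{2|2} Schrödinger operator, and exponential decay in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be the integrated density of states of the random Schrödinger operator associated with the $H^{2|2}$ model and the vertex-reinforced jump process (VRJP). We compute $\lim_{E\downarrow0}N(E)/\sqrt E$ in every dimension and at every disorder. In dimension two the limit is positive at every disorder. This follows from exponential decay of the zero-energy Green function, which also proves the conjectured positive recurrence of the planar VRJP and edge-reinforced random walk. In dimensions $d\ge3$ the square-root law has a unique threshold, and at weak disorder $N(E)\sim cE^{d/2}$.

## 1. Introduction

### The model

Fix $d\ge1$ and $W>0$. Let $(b_x)_{x\in\mathbb Z^d}$ be the positive random field with

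$$\mathbb E\,e^{-\frac12\langle\lambda,b\rangle}=\exp\Big(-W\sum_{\{x,y\}:\,x\sim y}\big(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\big)\Big)\prod_x(1+\lambda_x)^{-1/2}\tag{1}$$

for finitely supported $\lambda\ge0$. In the notation of [DRRZ], $b=2\beta$. Let $H=b-WP\ge0$, where $P$ is the adjacency operator. As in [DRRZ], $N$ is the integrated density of states of $\mathsf H=H/W$, so that $\int\varphi\,dN=\mathbb E[\varphi(\mathsf H)(0,0)]$.

For finite $D$, the restriction $H_D$ is positive definite. Its inverse, extended by zero, is a sum over nearest-neighbour paths:

$$G_D(x,y)=\sum_{\gamma:x\to y\text{ in }D}W^{|\gamma|}\prod_{i=0}^{|\gamma|}b_{\gamma_i}^{-1}.\tag{2}$$

Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$ and $\psi_n(x)=W\sum_{y\sim z,\ z\notin\Lambda_n}G_{\Lambda_n}(x,y)$. We use the following results of Sabot and Zeng [SZ, Theorems 1–2 and Proposition 3].

- Almost surely $G_{\Lambda_n}\uparrow G<\infty$ and $\psi_n\to\psi$. The limits are translation-covariant functions of $b$, and $H\psi=0$.
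- Either $\psi\equiv0$ a.s. and the VRJP is recurrent, or $\psi>0$ a.s. and it is transient.
- Put $h(x)=G(0,x)/G(0,0)$. When $\psi(0)=0$ a.s., the jump chain of the VRJP started at $0$ is a mixture of reversible chains with conductances $Wh(x)h(y)$. This representation also holds for non-constant weights.

For $d\ge3$, recurrence and transience are separated by a single value $W^*(d)\in(0,\infty)$ [P].

### Previous results

The main theorem of Disertori, Rapenne, Rojas-Molina and Zeng [DRRZ] is the bound

$$N(E)\ge c\,|\log E|^{-d}\sqrt E\qquad\text{for small }E.\tag{3}$$

They prove it for $d=1$, and for $d\ge2$ when $W$ is small. They also prove $N(E)\le2\sqrt{WE/\pi}$ in general, and $N(E)\le CE$ for $d\ge3$ and large $W$. I know of no later improvement on the lattice. For a continuum model on the line, Rapenne and Sabot [RS] found $N(E)=\sqrt E/\pi$.

For $d\ge2$, exponential decay of $G$ was known for small $W$ [DS, CZ]. For $d=2$ and arbitrary $W$, the best bounds were polynomial (Sabot [S], Kozma–Peled [KP]). Exponential decay in this case is stated as a conjecture in [BLPS], and positive recurrence as an open problem in [DMR]. The recent proofs of exponential decay for planar $O(n)$ models [O, DHY] concern spheres and are not used here.

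### New results

**Theorem 1.** For every $d\ge1$ and $W>0$,

$$\lim_{E\downarrow0}\frac{N(E)}{\sqrt E}=\sqrt{\frac{2W}{\pi}}\;\kappa_d(W),\qquad \kappa_d(W):=\mathbb E\Big[\frac{\mathbf 1_{\{\psi(0)=0\}}}{\|h\|_{\ell^2}}\Big],\tag{4}$$

with $1/\infty=0$. Moreover:

- **(a)** $\kappa_d(W)>0$ if $\sum_x\mathbb E\,G(0,x)^s<\infty$ or $\sum_x\mathbb E\,h(x)^s<\infty$ for some $s\in(0,1]$.
- **(b)** If $d\le2$, then $\kappa_d(W)>0$ for every $W>0$. Also $\kappa_2(W)\ge e^{-C(1+W)}$ for an absolute constant $C$.
- **(c)** $\kappa_d$ is non-increasing. For $d\ge3$ there is $W_{\rm IDS}\in(0,W^*(d)]$ such that $\kappa_d>0$ below $W_{\rm IDS}$ and $\kappa_d=0$ above it.

The proof of (3) in [DRRZ] starts from uniform finite-volume exponential bounds on one of the two moments in (a). By Fatou's lemma, Theorem 1 therefore replaces (3) by an exact asymptotic throughout its range. In $d=2$ it extends that range to all $W$, by the next theorem.

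**Theorem 2.** Let $d=2$. There is an absolute constant $C$ such that, for all $W>0$ and all $x,y$,

$$\mathbb E\,G(x,y)^{1/32}\le Ce^{-|x-y|/\xi},\qquad \xi=e^{C(1+W)}.$$

**Corollary 3.** On $\mathbb Z^2$, the jump chain of the VRJP with any constant weight is a mixture of positive recurrent Markov chains with exponentially decaying conductances. The same holds for the linearly edge-reinforced random walk with any constant initial weight.

The last result answers Open Question 1 of [DRRZ].

**Theorem 4.** For $d\ge3$ and $W\ge W_1(d)$ there is $D(W)\in(0,\infty)$ such that

$$N(E)\sim\frac1{\Gamma(1+d/2)}\Big(\frac{E}{4\pi D(W)}\Big)^{d/2}\qquad(E\downarrow0).$$

As $W\to\infty$, $D(W)\to1$, which is the value for the free Laplacian.

For $d\ge3$, I do not prove that $W_{\rm IDS}=W^*(d)$, nor that Theorem 4 holds in the whole transient phase.

## 2. Eliminating vertices

A *network* is a finite set $V$ with symmetric weights $w_{ij}\ge0$, $i\ne j$, whose positive weights form a connected graph. Its random matrix $H$ has off-diagonal entries $-w_{ij}$. The diagonal $b$ has density proportional to $\mathbf 1_{H>0}\,e^{-\langle1,H1\rangle/2}(\det H)^{-1/2}$.

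For $a\ge0$ define the probability density

$$\rho_a(y)=(2\pi y)^{-1/2}e^{-(y-a)^2/(2y)},\qquad y>0.$$

For a nonnegative vector or matrix, $|\cdot|$ denotes the sum of its entries. The following facts are from [STZ] and [SZ, Lemmas 4–5]; see also [LW].

**(F1)** The Laplace transform of $b$ is (1) with weights $w_{ij}$. So the law of $b_U$ depends only on the weights inside $U$ and the total weight from each vertex of $U$ to $V\setminus U$. Restrictions of $b$ to disjoint, mutually non-adjacent sets are independent. The variable $b_v$ has density $\rho_w$, where $w=\sum_jw_{vj}$.

**(F2)** Given $b_U$, the Schur complement of $H_U$ is the random matrix of the network on $V\setminus U$ with weights

$$w^U_{ij}=w_{ij}+\sum_{k,l\in U}w_{ik}H_U^{-1}(k,l)w_{lj}.$$

We call this *eliminating* $U$. It can be done in stages, in any order.

**(F3)** For $\eta\ge0$, $\mathbb E e^{-\langle\eta,H^{-1}\eta\rangle/2}=e^{-|\eta|}$. By scaling $\eta$, the variable $\langle\eta,H^{-1}\eta\rangle$ has the law of $|\eta|^2/Z^2$, where $Z$ is standard normal.

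Elimination was studied as a renormalization flow in [DMR]. Consider a single step. For a vertex $v$, put $w=\sum_jw_{vj}$, $p_i=w_{vi}/w$ and $T=w^2/b_v$. Eliminating $v$ adds $Tp_ip_j$ to $w_{ij}$. By (F1), $\mathbb Ee^{-\lambda T}=e^{w(1-\sqrt{1+2\lambda})}$, so

$$\mathbb ET=w,\qquad \mathbb E(T-w)^2=w,\qquad \mathbb E(T-w)^4=15w+3w^2.\tag{5}$$

**Lemma 5.** For $f:V\to\mathbb R$ let

$$X=\sum_{\{i,j\}}w_{ij}(f_i-f_j)^2,\qquad Y=\sum_{\{i,j\}}w_{ij}(f_i-f_j)^4.$$

Let $X',Y'$ be the same sums after eliminating $v$. Let $m$ and $\sigma^2$ be the mean and variance of $f_I-f_v$, where $I$ has law $p$. Then

$$X'-X=(T-w)\sigma^2-wm^2.\tag{6}$$

If $0\le f\le1$, then also

$$\mathbb EY'-Y\le5w\sigma^4+2wm^2.\tag{7}$$

*Proof.* Let $\mu_3,\mu_4$ be the central moments of $f_I$. The deleted edges contribute $w(\sigma^2+m^2)$ to $X$ and $w(\mu_4+4m\mu_3+6m^2\sigma^2+m^4)$ to $Y$. The added weights contribute $T\sigma^2$ and $T(\mu_4+3\sigma^4)$. This gives (6).

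If $0\le f\le1$, then $|\mu_3|\le\sigma^2$. Hence $\mathbb EY'-Y\le3w\sigma^4+4w|m|\sigma^2$, which implies (7). ∎

Write $\mathcal E^U(f)=\sum_{\{i,j\}\subset V\setminus U}w^U_{ij}|f_i-f_j|^2$. Iterating (6) gives

$$\mathbb E[\mathcal E^{U'}(f)\mid b_U]\le\mathcal E^U(f)\qquad(U\subset U'\subsetneq V).\tag{8}$$

Here $f$ may be complex and may depend on $b_U$. Taking indicator functions shows that all effective weights are integrable. A two-terminal form of (8) appears in [P].

## 3. Decay of the stiffness in two dimensions

Let $Q_L$ be the nearest-neighbour network on $\{0,\dots,L\}^2$, with weight $W/2$ on edges along the boundary and $W$ on the other edges. Then $Q_{kL}$ is obtained by adding the weights of $k^2$ translates of $Q_L$, which we call its *$L$-cells*.

For a cell $q$, let $\mathcal E_q$ be the quadratic form on $\partial q$ left by eliminating the interior of $q$. Eliminating all cell interiors leaves the form $\sum_q\mathcal E_q$. By (F1), the forms $\mathcal E_q$ are independent, and identically distributed up to translation.

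Define the *stiffness*

$$\nu_L=\mathbb E\,\mathcal E_{Q_L}(x\mapsto x_1/L)>0.$$

Then $\nu_1=W$, and (8) gives $\nu_{kL}\le\nu_L$. By the symmetry between the two coordinates,

$$\mathbb E\,\mathcal E_{Q_L}(g)\le2L^2\,\mathrm{Lip}(g)^2\,\nu_L\tag{9}$$

for deterministic $g$, where $\mathrm{Lip}$ refers to Euclidean distance.

**Proposition 6.** Let $K=2^{16}$. There is an absolute constant $c>0$ such that, for all $W>0$ and $l\ge1$,

$$\nu_{3Kl}\le\nu_l-c\,\frac{\nu_l}{1+\nu_l}.$$

The idea is as follows. If the stiffness barely decreases, then the quadratic energy $X$ is concentrated. This step is modelled on subadditivity arguments in homogenization [AKM]. By (5)–(7), the quartic energy $Y$ can grow only through the fluctuations or the decrease of $X$, so $Y$ stays small. The energy is then carried by short edges. But short edges along the boundary of a square can carry only a small fraction of it.

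*Proof.* Put

$$L=Kl,\quad \nu=\nu_l,\quad \Delta=\nu_l-\nu_{3L}\in[0,\nu],\quad f(x)=x_1/L,\quad X=\mathcal E_{Q_L}(f).$$

**Step 1: concentration of $X$.** Split $Q_{3L}$ into nine $L$-cells and let

$$\phi=f\cdot\min\{1,\mathrm{dist}(\cdot,\partial Q_{3L})/L\}.$$

This function vanishes on $\partial Q_{3L}$, equals $f$ on the central cell, and has $\mathrm{Lip}(\phi)\le4/L$. Using the associated bilinear forms, set

$$A=\sum_q\mathcal E_q(f,\phi),\qquad B=\sum_q\mathcal E_q(\phi)>0.$$

By (9), $\mathbb EB\le288\nu$.

Condition on $b$ in the cell interiors and apply (8) to $f-(A/B)\phi$, which equals $f$ on $\partial Q_{3L}$. This gives

$$9\nu_{3L}\le9\nu_L-\mathbb E[A^2/B].$$

By Cauchy–Schwarz, $\mathbb E|A|\le(9\Delta\cdot288\nu)^{1/2}\le51\sqrt{\nu\Delta}$.

The central term of $A$ has the law of $X$ and is independent of the other eight terms. Conditional Jensen therefore gives

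$$\mathbb E|X-\nu_L|\le\mathbb E|A-\mathbb EA|\le102\sqrt{\nu\Delta}.\tag{10}$$

**Step 2: the quartic energy.** In $Q_L$, first eliminate the interiors of the $K^2$ cells of side $l$. Call this time $0$. Then eliminate the remaining $n$ interior vertices one at a time, in a fixed order. Let $\mathcal F_k$ be generated by $b$ on the vertices eliminated by time $k$.

Let $X_k,Y_k$ be the sums of Lemma 5 at time $k$, and let $w_k,m_k,\sigma_k$ refer to the next vertex to be eliminated. At time $0$ every edge lies within one $l$-cell, so

$$\mathbb EX_0=\nu,\qquad Y_0\le K^{-2}X_0,\qquad X_n=X.$$

Put $D_k=\sum_{j<k}w_jm_j^2$. By (6), $M_k=X_k+D_k-\nu$ is a martingale of mean zero, and $\mathbb ED_n=\nu-\nu_L\le\Delta$. Together with (10), this gives

$$\max\{\mathbb E|X-\nu|,\ \mathbb E|M_n|\}\le\alpha:=104\sqrt{\nu\Delta}.\tag{11}$$

Let $r=10\sqrt{1+\nu}$ and $\tau=n\wedge\min\{k:|M_k|>r\}$. Doob's inequality gives

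$$\mathbb P(\tau<n)\le\alpha/r.\tag{12}$$

By (5) and (6), the increment $J=M_{k+1}-M_k$ has conditional variance $v_k=w_k\sigma_k^4$. On $\{k<\tau\}$ we have $v_k\le w_k\sigma_k^2\le X_k\le\nu+r$. So on this event (5) yields

$$\mathbb E[J^4\mid\mathcal F_k]\le(15+3v_k)v_k\le r^2v_k/2,$$

and hence $\mathbb E[J^2\mathbf 1_{|J|\le r}\mid\mathcal F_k]\ge v_k/2$.

Let $\Psi$ be the even $C^1$ convex function with $\Psi(0)=0$ and $\Psi''=(2r)^{-1}\mathbf 1_{[-2r,2r]}$. Then $0\le\Psi(x)\le|x|$. On $\{k<\tau\}$,

$$\Psi(M_k+J)-\Psi(M_k)-\Psi'(M_k)J\ge\frac{J^2}{4r}\mathbf 1_{|J|\le r}.$$

Taking expectations and summing, we obtain

$$\mathbb E\sum_{k<\tau}v_k\le8r\,\mathbb E|M_\tau|\le8r\,\mathbb E|M_n|\le8r\alpha.$$

Now sum (7) up to time $\tau$:

$$\mathbb EY_\tau\le K^{-2}\nu+40r\alpha+2\Delta.\tag{13}$$

**Step 3: short boundary edges.** Let $\delta=K^{-1/2}=1/256$ and

$$g(x)=\delta\,e^{\mathrm if(x)/\delta}\Big(1-\frac{\mathrm{dist}(x,\partial Q_L)}{\delta L}\Big)_+ .$$

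Then $\mathrm{Lip}(g)\le2/L$, and $g$ vanishes on all but at most $4\delta K^2$ of the $l$-cells. By (8) and (9),

$$\mathbb E\,\mathcal E_{Q_L}(g)\le4\delta K^2\cdot8K^{-2}\nu=\nu/8.$$

Let $i,j\in\partial Q_L$. If $|f_i-f_j|\le\delta$, then $(f_i-f_j)^2\le2|g_i-g_j|^2$. Otherwise $(f_i-f_j)^2\le K(f_i-f_j)^4$. Thus

$$X\le2\mathcal E_{Q_L}(g)+KY_n.$$

Integrate this over $\{\tau=n\}$ and use (11)–(13):

$$\nu-\frac{\nu\alpha}{r}-\alpha\ \le\ \mathbb E[X\mathbf 1_{\tau=n}]\ \le\ \frac\nu4+\frac\nu K+K(40r\alpha+2\Delta).$$

Since $\nu\le r^2$, $r\ge1$ and $2\Delta\le\alpha$, it follows that $\nu/2\le43Kr\alpha$. Substituting the values of $r$ and $\alpha$ gives $\Delta\ge c\nu/(1+\nu)$. ∎

## 4. Exponential decay

### A finite-size criterion

Here $d$ is arbitrary. For $L\ge1$ and $a\in\mathbb Z^d$, let

$$B_a=La+\{0,\dots,L-1\}^d,\qquad B_a^*=\bigcup_{|a'-a|_\infty\le1}B_{a'},\qquad A_a=B_a^*\setminus B_a.$$

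The total effective weight across the annulus $A_a$ is

$$\Gamma_a=W^2\sum_{z\in B_a,\ z'\notin B_a^*}\ \sum_{i\sim z,\ j\sim z'}G_{A_a}(i,j).$$

**Proposition 7.** Let $s=4^{-d}$. There are $\varepsilon_d,C_d>0$, depending only on $d$, such that $\mathbb E\Gamma_0\le\varepsilon_d$ implies

$$\mathbb E\,G(x,y)^{s/2}\le C_de^{-|x-y|_\infty/L}\qquad\text{for all }x,y.$$

The proof is a block version of the fractional moment method [AM, CZ]. By (F3), a whole block costs no more than a single site.

*Proof.* It suffices to bound $G_D(x,y)$ uniformly in finite $D$. By (F1), we may work in the network of a box $V$ that contains all relevant blocks in its interior.

Let $B\subset V$, and let $\eta\ge0$ be supported in $B$ and be a function of $b_{V\setminus B}$. For $D'\subset V$ we have $G_{D'}\le G_V$ entrywise. So (F2) and (F3) give

$$\mathbb E[\langle\eta,G_{D'}\eta\rangle^s\mid b_{V\setminus B}]\le c_s|\eta|^{2s},\qquad c_s=\mathbb E|Z|^{-2s}<\infty.\tag{14}$$

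If $\zeta$ is a second such vector, two applications of Cauchy–Schwarz give

$$\mathbb E[\langle\eta,G_{D'}\zeta\rangle^s\mid b_{V\setminus B}]\le c_s|\eta|^s|\zeta|^s.\tag{15}$$

Let $x\in B_{a_0}$. If $y\notin B^*_{a_0}$, cut each path in (2) at its last visit to $B_{a_0}$, and again at its next exit from $B^*_{a_0}$. The remainder starts in a block $B_{a_1}$ with $|a_1-a_0|_\infty=2$, and it avoids $B_{a_0}$. Repeat until $y\in B^*_{a_n}$. This yields

$$G_D(x,y)=\sum_{n,\ a_1,\dots,a_n}\langle\delta_x,G_{D_0}R_0G_{D_1}R_1\cdots R_{n-1}G_{D_n}\delta_y\rangle.\tag{16}$$

Here the $a_k$ are distinct, $D_k=D\setminus\bigcup_{j<k}B_{a_j}$, and $R_k$ is supported on $B_{a_k}\times B_{a_{k+1}}$, where

$$R_k(z,z')=W^2\sum_{i\sim z,\ j\sim z'}G_{A_{a_k}\cap D_k}(i,j).$$

There are at most $5^{dn}$ terms of length $n$, and only $n\ge|x-y|_\infty/(2L)-1$ occurs. Also $|R_k|\le\Gamma_{a_k}$. Each $R_k$ is either identically zero or a.s. nonzero, and we discard the zero terms.

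Fix a term. Put $\hat R_k=R_k/|R_k|$, $\eta_0=\delta_x$, $\eta_{k+1}=\hat R_k^{\mathsf T}1$, and

$$T_k=\langle\eta_k,G_{D_k}\hat R_k\cdots\hat R_{n-1}G_{D_n}\delta_y\rangle.$$

For $k<n$, write $T_k=\langle\eta_k,G_{D_k}\zeta_k\rangle$ with $\zeta_k=\hat R_kG_{D_{k+1}}\cdots G_{D_n}\delta_y$. Both vectors are supported in $B_{a_k}$, with $|\eta_k|=1$ and $|\zeta_k|=T_{k+1}$.

Neither vector depends on $b$ in $B_{a_k}$. Indeed, $\zeta_k$ depends only on $b$ in $D_{k+1}$, and for $k\ge1$, $\eta_k$ depends only on $b$ in $A_{a_{k-1}}$. So (15) gives $\mathbb ET_k^s\le c_s\mathbb ET_{k+1}^s$.

Next, Cauchy–Schwarz and (14), applied separately to $\eta_n$ and $\delta_y$, give $\mathbb ET_n^s\le c_s$. Therefore $\mathbb ET_0^s\le c_s^{n+1}$.

Within each of the $4^d=1/s$ classes of $\mathbb Z^d$ modulo $4$, the $\Gamma_a$ are independent. Hölder's inequality over the classes gives

$$\mathbb E\prod_{k<n}\Gamma_{a_k}^s\le(\mathbb E\Gamma_0)^{sn}.$$

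Our term of (16) is at most $T_0\prod_{k<n}\Gamma_{a_k}$. By subadditivity of $t\mapsto t^{s/2}$ and Cauchy–Schwarz,

$$\mathbb E\,G_D(x,y)^{s/2}\le c_s^{1/2}\sum_{n\ge|x-y|_\infty/(2L)-1}\big(5^dc_s^{1/2}\varepsilon_d^{s/2}\big)^n.$$

Choose $\varepsilon_d$ so that the bracket equals $e^{-2}$. ∎

If $f=1$ on $B_0$ and $f=0$ off $B_0^*$, then $\Gamma_0=\mathcal E^{A_0}(f)$. Thus (8) has two immediate consequences.

- For $d=1$, linear interpolation gives $\mathbb E\Gamma_0\le2W/(L+1)$. So the criterion holds for every $W$, with $L$ large.
- For any $d$, taking $L=1$ and $f=\mathbf 1_{\{0\}}$ gives $\mathbb E\Gamma_0\le2dW$. So the criterion holds for small $W$.

### Proof of Theorem 2

Work in the translate of $Q_{5L}$ on $[-2L,3L]^2$, with

$$f=\big(1-\mathrm{dist}(\cdot,[0,L]^2)/L\big)_+ .$$

This function is $1$ on $B_0$ and $0$ off $B_0^*$. It is constant on every $L$-cell except the eight that surround $[0,L]^2$, and their interiors lie in $A_0$. Eliminate those interiors first. Then (8) and (9) give

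$$\mathbb E\Gamma_0\le16\nu_L.$$

Start from $\nu_1=W$ and follow the scales $L=(3K)^j$. By Proposition 6, $\nu_L$ drops by at least a positive absolute constant at each step, as long as $\nu_L>\varepsilon_2/16$. Hence $16\nu_L\le\varepsilon_2$ for some $L\le e^{C(1+W)}$. Proposition 7, with $s/2=1/32$, finishes the proof. ∎

### Proof of Corollary 3

By Theorem 2 and Borel–Cantelli, $G(0,x)$ decays exponentially almost surely. So do $\psi_n(0)$ and the conductances $Wh(x)h(y)$. Thus $\psi(0)=0$ and the conductances are summable, which proves the claim for the VRJP.

The edge-reinforced walk with initial weight $W$ is the jump chain of the VRJP with i.i.d. $\mathrm{Gamma}(W,1)$ weights [ST, Theorem 1]. Generate these weights by letting each unit square give independent $\mathrm{Gamma}(W/2,1)$ weights to its four sides. Define each cell as the sum of its unit squares.

With this definition, the forms $\mathcal E_q$ are again i.i.d. and symmetric in the two coordinates, and $\nu_1=W$. The $\Gamma_a$, defined with the actual weights, are identically distributed and independent within each class modulo $4$. Lemma 5, (8) and (14) hold conditionally on the weights.

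These are the only properties used above. So Theorem 2 holds for these weights, once they are included in every conditioning. The weights a.s. grow at most logarithmically in $|x|$, so the same conclusion follows. ∎

## 5. Proof of Theorem 1

### The limit (4)

Let $\mathcal F=\sigma(b_x:x\ne0)$ and $y=1/G(0,0)$. After eliminating $\Lambda_n\setminus\{0\}$ in a larger box, the vertex $0$ has diagonal entry $y_n=1/G_{\Lambda_n}(0,0)$ and total weight $a_n=\psi_n(0)y_n$. By (F1) and (F2), $y_n$ has conditional density $\rho_{a_n}$ given $b_{\Lambda_n\setminus\{0\}}$.

We have $y_n\to y$ and $a_n\to a:=\psi(0)y$, so $a$ is $\mathcal F$-measurable. The map $a\mapsto\rho_a$ is continuous in $L^1$. Testing against bounded local $\mathcal F$-measurable functions and bounded continuous functions of $y_n$ shows that $y$ has conditional density $\rho_a$ given $\mathcal F$.

For $\varepsilon>0$ let $G^\varepsilon=(H+\varepsilon)^{-1}$ and $h_\varepsilon=G^\varepsilon(0,\cdot)/G^\varepsilon(0,0)$. Finitely supported functions form a core for $H$, so $G^\varepsilon$ is the increasing limit of its finite-volume versions. By (2), $h_\varepsilon(x)$ is a sum over paths from $x$ stopped on first hitting $0$, with no factor at $0$. Hence $h_\varepsilon$ is $\mathcal F$-measurable and increases to $h$ as $\varepsilon\downarrow0$.

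The finite-volume resolvent identity and monotone convergence give

$$G(0,0)-G^\varepsilon(0,0)=\varepsilon\sum_xG(0,x)G^\varepsilon(0,x).$$

Equivalently,

$$G^\varepsilon(0,0)=\frac1{y+\varepsilon S_\varepsilon},\qquad S_\varepsilon:=\sum_xh(x)h_\varepsilon(x).$$

Here $S_\varepsilon$ is $\mathcal F$-measurable and $1\le S_\varepsilon\uparrow\|h\|_{\ell^2}^2$. Also $\Phi:=\varepsilon S_\varepsilon\to0$, because $G^\varepsilon(0,0)\uparrow G(0,0)$. Substituting $y=\Phi u$ gives

$$\sqrt\varepsilon\;\mathbb E[G^\varepsilon(0,0)\mid\mathcal F]=S_\varepsilon^{-1/2}\int_0^\infty\frac{e^{-(\Phi u-a)^2/(2\Phi u)}}{\sqrt{2\pi u}\,(1+u)}\,du.$$

The exponential is at most $1$ and tends to $\mathbf 1_{\{a=0\}}$. By dominated convergence, $\sqrt\varepsilon\,\mathbb EG^\varepsilon(0,0)\to\sqrt{\pi/2}\,\kappa_d(W)$. With $\varepsilon=Wt$ this reads

$$\sqrt t\int\frac{dN(E)}{E+t}\longrightarrow \ell:=\sqrt{\pi W/2}\;\kappa_d(W)\qquad(t\downarrow0).$$

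The integral is the Laplace transform of the decreasing function $\hat N(u)=\int e^{-uE}dN(E)$. Karamata's Tauberian theorem and the monotone density theorem [BGT, §1.7], which both allow $\ell=0$, give $\sqrt u\,\hat N(u)\to\ell/\sqrt\pi$ as $u\to\infty$. A second application of Karamata's theorem gives $N(E)/\sqrt E\to2\ell/\pi$. This is (4).

### Parts (a) and (b)

Either hypothesis in (a) gives $\sum_xG(0,x)<\infty$ a.s. Then $\|h\|_{\ell^2}<\infty$ and

$$\psi_n(0)\le2dW\sum_{|x|_\infty=n}G(0,x)\to0.$$

So $\kappa_d(W)>0$. By Section 4, this applies to all $W$ when $d\le2$, and to small $W$ in every dimension.

Let $d=2$. Since $G(0,0)\ge1/b_0$, we have $\|h\|_{\ell^2}\le b_0\sum_xG(0,x)$. Also $\mathbb Eb_0=4W+1$. Theorem 2 and Cauchy–Schwarz give $\mathbb E\|h\|_{\ell^2}^{1/64}\le e^{C(1+W)}$. By Jensen's inequality,

$$\kappa_2(W)\ge\big(\mathbb E\|h\|_{\ell^2}^{1/64}\big)^{-64}\ge e^{-64C(1+W)}.$$

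### Part (c)

We use two known facts about the inverse $\mathcal G$ of the random matrix of a network. Fix a vertex $o$.

*Convex order* [P, Theorem 5]. Suppose two networks differ only in the weight of one edge, and $\mathcal G^-$ corresponds to the smaller weight. There is a coupling with $\mathcal G^-(o,o)=\mathcal G^+(o,o)$ and $\mathbb E[\mathcal G^-(o,x)\mid\mathcal G^+]=\mathcal G^+(o,x)$ for all $x$. So the mean of a nonnegative convex function of the vector $\mathcal G(o,\cdot)/\mathcal G(o,o)$ is non-increasing in each weight.

*Change of root* ([ST, Theorem 2], [STZ, Theorem 3]). The field $u=\log\mathcal G(o,\cdot)$, centred to have sum zero, has density $e^{u_o}$ times a function that does not depend on $o$. So for $F\ge0$ homogeneous of degree $0$,

$$\mathbb E\Big[\frac{\mathcal G(o,x)}{\mathcal G(o,o)}F(\mathcal G(o,\cdot))\Big]=\mathbb E\,F(\mathcal G(x,\cdot)).$$

Apply these facts to the network obtained by collapsing $\mathbb Z^d\setminus\Lambda_n$ to one vertex $o$. By (F1), (F2) and Schur's formula, its inverse can be realized with $\mathcal G_n(o,x)/\mathcal G_n(o,o)=\psi_n(x)$ and

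$$\mathcal G_n=G_{\Lambda_n}+Z^{-2}\,\psi_n\otimes\psi_n\quad\text{on }\Lambda_n\times\Lambda_n,$$

where $Z$ is an independent standard normal variable.

Let $m\le n$, and let $\|\cdot\|_{(m)}$ be the norm of $\ell^2(\Lambda_m)$. Changing the root with $F(g)=g(x)/\|g\|_{(m)}$ and summing over $x$ gives

$$\mathbb E\|\psi_n\|_{(m)}=\sum_{x\in\Lambda_m}\mathbb E\frac{\mathcal G_n(x,x)}{\|\mathcal G_n(x,\cdot)\|_{(m)}}.$$

The ratios lie in $[0,1]$, and $\mathcal G_n$ converges to the stationary kernel $\mathcal G_\infty=G+Z^{-2}\psi\otimes\psi$. Bounded convergence and translation invariance yield

$$\lim_{m\to\infty}\lim_{n\to\infty}\frac{\mathbb E\|\psi_n\|_{(m)}}{|\Lambda_m|}=\mathbb E\frac{\mathcal G_\infty(0,0)}{\|\mathcal G_\infty(0,\cdot)\|_{\ell^2}}=\kappa_d(W).$$

The last equality is immediate if $\psi\equiv0$. If $\psi>0$, both sides vanish, because a positive stationary field is a.s. not in $\ell^2$.

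By convex order, the left side is non-increasing in $W$. Finally, $\kappa_d$ is positive for small $W$, and it vanishes for $W>W^*(d)$ because then $\psi>0$. ∎

## 6. Proof of Theorem 4

### Moments of $\psi$

Let $u=\log\psi_n$ and $m=W^{1/8}$. For $d\ge3$ and large $W$, the estimates of [DSZ], in the form given in [DRRZ, Appendix B], state that

$$\mathbb E\cosh^m(u_x-u_z)\le2,\qquad\mathbb E\cosh^m(u_z)\le2\qquad(x\in\Lambda_n,\ z\in\partial\Lambda_n).$$

Since $|u_0|/2\le\max(|u_0-u_z|,|u_z|)$, Fatou's lemma gives $\mathbb E\cosh^m(\frac12\log\psi(0))\le4$. So $\psi>0$. Moreover, for each fixed $p<\infty$,

$$\psi(0)^{\pm1}\in L^p\ \text{ for large }W,\qquad \psi(0)^{\pm1}\to1\ \text{ in }L^p\ \text{ as }W\to\infty.\tag{17}$$

### Reduction to a conductance model

As in [SZ], conjugate by $\psi$. Put $\omega_{xy}=\psi(x)\psi(y)$ and $\theta=\psi^2$. Since $\mathsf H\psi=0$, the operator $-\psi^{-1}\mathsf H\psi$ generates the walk with jump rates $\omega_{xy}/\theta(x)$. Exhausting $\mathbb Z^d$ by boxes shows that its transition probabilities are

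$$P_t(0,x)=e^{-t\mathsf H}(0,x)\,\psi(x)/\psi(0).\tag{18}$$

The pair $(\omega,\theta)$ is stationary and mixing, since it is a factor of the 1-dependent field $b$. Also $\theta$ is a function of $\omega$: the ratios $\psi(2je_1)/\psi(0)$ are determined by $\omega$, and their averages over $j$ tend to $\mathbb E\psi(0)/\psi(0)$.

We apply the quenched local limit theorem of Andres and Taylor [AT, Theorem 1.5 and Remark 1.3]. It holds for stationary ergodic environments in which $\omega^{\pm1}$ and $\theta^{\pm1}$ have finite moments of a sufficiently high order depending on $d$. It gives, almost surely,

$$R^de^{-2R^2\mathsf H}(0,0)=R^dP_{2R^2}(0,0)\longrightarrow\frac{\theta(0)}{\mathbb E\theta(0)}(8\pi D)^{-d/2}\qquad(R\to\infty,\ R\in\mathbb N).\tag{19}$$

Here $2D=(\det\bar\Sigma^2)^{1/d}/\mathbb E\theta(0)$, and $\bar\Sigma^2$ is the covariance matrix of the walk with rates $\omega$. By the classical harmonic and arithmetic mean bounds (see [B]), $\bar\Sigma^2$ lies between the diagonal matrices with entries $2/\mathbb E[\omega_{0e_i}^{-1}]$ and $2\,\mathbb E\omega_{0e_i}$. So (17) gives $D\to1$ as $W\to\infty$.

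### Uniform integrability

To take expectations in (19), we use an anchored Nash argument in the spirit of [MO]. Put

$$f_t=e^{-t\mathsf H}\delta_0\ge0,\qquad y(t)=\sum_xf_t(x)^2,\qquad k=2d,\qquad Y=\sup_{0<t\le R^2}(t/R^2)^ky(t)\le1.$$

Let $B=\Lambda_{AR}$, where the integer $A\ge1$ will be fixed below. Constants $C$ depend only on $d$, and constants $C_A$ also on $A$.

*Outside $B$.* Let $\phi(x)=(1+|x|)^{2k}$ and $z(t)=\sum_x\phi(x)^2f_t(x)^2$. The bound $e^{-t\mathsf H}(x,x')\le e^{tP}(x,x')$ justifies differentiating $z$. Since $\mathsf H\ge0$,

$$\langle\phi^2f_t,\mathsf Hf_t\rangle\ge-\sum_{\{x,x'\}:\,x\sim x'}f_t(x)f_t(x')\big(\phi(x)-\phi(x')\big)^2.$$

By Hölder's inequality, $z'\le Cz^{1-1/(2k)}y^{1/(2k)}$. Integrating with $y(t)\le Y(t/R^2)^{-k}$ gives $z(t)\le C(1+R^{4k}Y)$ for $t\le R^2$. Hence

$$\sum_{x\notin B}f_t(x)^2\le CR^{-4k}+CA^{-4k}Y.\tag{20}$$

*Inside $B$.* Write $f=f_t$, and let $\|\cdot\|_p$ denote volume-averaged norms on $B$. Put $M=\|\psi\|_{4d}+\|\psi^{-1}\|_{4d}$ and $v=f/\psi$. The ground-state representation gives

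$$\sum_{\{x,x'\}:\,x\sim x'}\omega_{xx'}\big(v(x)-v(x')\big)^2\le\langle f,\mathsf Hf\rangle.$$

Use the Sobolev inequality $\|v\|_{p^*}\le C_A(R\|\nabla v\|_p+\|v\|_1)$, with $\frac1p=\frac12+\frac1{4d}$ and $\frac1{p^*}=\frac1p-\frac1d$. With $\frac1q=\frac12-\frac1{2d}$, Hölder's inequality gives

$$\|f\|_q\le M\|v\|_{p^*}\le C_AM^2\big(R^{1-d/2}\langle f,\mathsf Hf\rangle^{1/2}+\|f\|_2\big).$$

By (18), $\sum_x\psi(x)f(x)\le\psi(0)$. Therefore

$$\|f\|_{2/3}\le\|\psi^{-1}\|_2\,\|\psi f\|_1\le MR^{-d}\psi(0).$$

Interpolation gives $\|f\|_2\le\lambda\|f\|_q+\lambda^{-k}\|f\|_{2/3}$ for every $\lambda>0$. For $0<\varepsilon\le1$, take $\lambda$ to be a small multiple, depending on $A$ and $d$, of $\sqrt\varepsilon/M^2$. This yields

$$\sum_{x\in B}f(x)^2\le\varepsilon R^2\langle f,\mathsf Hf\rangle+C_A\,\varepsilon^{-k}M^{4k+2}\psi(0)^2R^{-d}.\tag{21}$$

*Conclusion.* Put $\tau=t/R^2\in(0,1]$ and $\varepsilon=2\tau/(k+1)$. Since $y'=-2\langle f,\mathsf Hf\rangle$, (20) and (21) give

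$$\frac{d}{d\tau}\big(\tau^{k+1}y(\tau R^2)\big)\le C_AM^{4k+2}\psi(0)^2R^{-d}+CR^{-4k}+CA^{-4k}Y.$$

Integrating and dividing by $\tau$ shows that $Y$ is at most the right-hand side. Fix $A$ so that $CA^{-4k}\le1/2$. Then

$$R^de^{-2R^2\mathsf H}(0,0)=R^dy(R^2)\le C\big(1+M^{4k+2}\psi(0)^2\big).$$

By (17), Jensen's inequality and stationarity, the right side is bounded in $L^2$, uniformly in $R$, once $W\ge W_1(d)$.

We may therefore take expectations in (19). By monotonicity in $t$,

$$\int e^{-tE}dN(E)\sim(4\pi Dt)^{-d/2}\qquad(t\to\infty).$$

Karamata's theorem gives Theorem 4. ∎
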